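\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

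\begin{document}

\title[Relative commutants in crossed products]
{Relative Commutants of Factors in Crossed Products by Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the relative commutant of an arbitrary factor in its crossed
product by a real or $p$-adic Lie group with semisimple Lie algebra: it is
generated by the unitaries coming from inner automorphisms.
In particular, every outer action of such a group is strictly outer.
Among real Lie groups, this property characterizes semisimplicity.
For a general Lie group, an outer action is strictly outer as soon as its
restrictions to abelian subgroups are.
A similar criterion holds for all locally compact groups.
\end{abstract}

\maketitle

\section{Introduction}
The relative commutant theorem of A.~Connes and M.~Takesaki \cite{CT} says
that the commutant of a factor inside its crossed product by the modular
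automorphism group is just the center of that crossed product.
With its help, M.~Izumi proved an automatic minimality theorem: an action of
a compact group on a type III factor is minimal if it is faithful on the flow
of weights \cite[Theorem 5.9]{I}.
He also showed that semisimplicity of the group restricts the type of the
fixed point algebra \cite[Corollary 5.14]{I}.

For an action $\alpha$ of a locally compact group $G$ on a factor $M$, the
role of minimality is played by \textit{strict outerness} \cite{V1},
\cite{V2}, that is, the condition
$$M'\cap(M\rtimes_\alpha G)=\C.$$
A strictly outer action is \textit{outer}: $\alpha_g$ is not inner for
$g\neq e$.
For discrete groups the converse follows from Fourier expansion, but it
fails already for $\R$ (see \cite[Section 4]{MV}).
The purpose of this paper is to locate the source of the difference between
the two notions.

We show that there is no difference when $G$ is a real or $p$-adic Lie group
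with semisimple Lie algebra, such as $SL_n(\R)$ or $SL_n(\Q_p)$.
More precisely, for every action of such a group on any factor, the relative
commutant is the twisted group von Neumann algebra of the subgroup acting by
inner automorphisms (Theorem \ref{semisimple}).
Every other real Lie group has an outer action that is not strictly outer
(Theorem \ref{converse}).
For such groups the obstruction is always abelian: an outer action of a real
Lie group is strictly outer if and only if its restriction to every closed
connected abelian normal subgroup is strictly outer.
For an arbitrary locally compact group, it suffices to test the closed
subgroups with relatively compact commutator subgroup (Theorem
\ref{criterion}).
As applications, we show that every non-trivial action of $PSL_n(\R)$ on a
II$_1$ factor is strictly outer, and we obtain a non-compact counterpart of
Izumi's result on types.

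As far as we know, earlier results of this kind for non-compact groups
restrict the factor or assume more than outerness.
A.~Marrakchi and S.~Vaes \cite{MV} proved that outer actions on full factors
are strictly outer.
B.~Morando \cite{Mo} obtained the same conclusion for semifinite factors when
no $\alpha_g$, $g\neq e$, is approximately inner.
Neither result applies to the AFD II$_1$ factor.
For groups with a compact open subgroup, the question reduces to that
subgroup (see \cite{BB} and \cite[Section 1]{Ni}).
The work closest to ours is that of C.~Houdayer and A.~Marrakchi
\cite[Theorem D, Corollary E]{HM}.
For trace preserving actions of abelian groups, they treat elements of the
relative commutant as operator valued distributions and find a ``resonance''
between the action and its dual.
They deduce that a trace preserving outer flow with full Connes spectrum is
strictly outer.
Our criterion reduces the question for Lie groups to the abelian case, and
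our Lemma \ref{resonance} may be regarded as an asymptotic form of resonance.

The proofs rest on one commutation relation.
Writing an element of the relative commutant formally as
$x=\int x_g\,dg$ with $x_g\in Mu_g$, we have $x_gy=u_gyu_g^*x_g$ for every
other element $y$.
This is the braided commutativity familiar from Yetter-Drinfeld algebras
\cite{NY}, and it allows two elements to be exchanged in two different ways.
In Section 3, we compare the two ways algebraically, and descend along the
derived series.
In Section 4, we treat groups with perfect Lie algebra.
There we compare the two ways at small scales, and show that suitable
products are square integrable as distributions on $G$.
This forces the action to be inner near the identity.
In the real case, small scales are reached by the Solovay-Kitaev argument
\cite{DN}, \cite{Ku}.
A related use of short words to propagate approximate invariance appears in
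D.~Dolgopyat's work on compact group extensions \cite{D}.

\section{The Support Group}
We begin with notation.
Our references for crossed products and coactions are \cite{Ha} and
\cite{NT}.
Von Neumann algebras have separable preduals, locally compact groups are
second countable and carry a left Haar measure, and actions are continuous.
A \textit{Lie group} is a real or $p$-adic Lie group, not necessarily
connected.
The zero Lie algebra counts as semisimple.

Let $\alpha$ be an action of a locally compact group $G$ on a factor $M$.
We let $M$ act standardly on $\cH_0$, with the canonical implementation $U$
of $\alpha$.
The crossed product $N=M\rtimes G$ acts on $\cH=\cH_0\otimes L^2(G)$ and is
generated by $M=M\otimes 1$ and $u_g=U_g\otimes\lambda_g$.
It commutes with the right regular representation.
We set
$$\cC=M'\cap N,\qquad \beta_g=\Ad u_g|_{\cC},\qquad
\cC_H=M'\cap(M\rtimes H)$$
for a closed subgroup $H$.
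We denote by $I(\alpha)$ the group of those $g$ for which $\alpha_g$ is
inner, and choose unitaries $w_g\in M$ with $\alpha_g=\Ad w_g$,
$g\in I(\alpha)$, in a Borel way.

The algebra $L^\infty(G)$ acts on $\cH$ by multiplication.
The dual coaction $\delta:N\to N\otimes L(G)$ is
$\delta(x)=W(x\otimes1)W^*$, where $W\in L^\infty(G)\otimes L(G)$ is the
function $h\mapsto\lambda_h$.
Its fixed point algebra is $M$.
For $\varphi$ in the Fourier algebra $A(G)=L(G)_*$, we set
$\varphi\cdot x=(\id\otimes\varphi)\delta(x)$, so that
$$\varphi\cdot(au_g)=\varphi(g)au_g,\quad a\in M.$$
This is a normal $M$-bimodule map, and so it preserves $\cC$.
The \textit{support} of $x\in N$ is the complement of the largest open set
$O$ such that $\varphi\cdot x=0$ for every $\varphi$ with compact support in
$O$.
We use the following standard facts (see \cite[Chapters IV, VII]{NT},
\cite{TT}, \cite[Section 3]{BB}).
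\begin{itemize}
\item[(S1)] Only $0$ has empty support, and
$\supp(\varphi\cdot x)\subset\supp\varphi\cap\supp x$.
If $\supp x$ is compact and $\varphi=1$ near it, then $\varphi\cdot x=x$.
\item[(S2)] $\supp x^*=(\supp x)^{-1}$, and
$\supp xy\subset(\supp x)(\supp y)$ when one of the supports is compact.
\item[(S3)] For a closed subgroup $H$, we have $\supp x\subset H$ if and only
if $x\in M\rtimes H$.
The support may then be computed in $M\rtimes H$.
\item[(S4)] If $\supp x$ is compact, $x$ maps vectors supported in a closed
set $E\subset G$ to vectors supported in $(\supp x)E$.
\end{itemize}

\begin{definition}
The \textit{support group} $K(\alpha)$ is the closure of the union of the
supports of the elements of $\cC$.
We say that $\alpha$ has \textit{full support} if $K(\alpha)=G$.
\end{definition}

\begin{lemma}\label{group}
The following hold:
\begin{itemize}
\item[$(1)$] If open sets $O_1,\dots,O_m$ meet $K(\alpha)$, there exist
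$x_i\in\cC$ with compact support in $O_i$ such that $x_1\cdots x_m\neq0$.
\item[$(2)$] $K(\alpha)$ is a closed normal subgroup containing $I(\alpha)$.
The restriction of $\alpha$ to any open subgroup of $K(\alpha)$ has full
support.
\end{itemize}
\end{lemma}

\begin{proof}
(1). Let $O$ be an open set meeting $K(\alpha)$, and let $\cE\neq\{0\}$ be the
set of elements of $\cC$ with compact support in $O$.
Let $p\in\cC$ be the smallest projection with $xp=x$ for all $x\in\cE$.
By induction on $m$, it suffices to show $p=1$.
Since $\cE$ is an $A(G)$-module, $\delta(x)((1-p)\otimes1)=0$ for $x\in\cE$,
and so $\delta(p)\leq p\otimes 1$.
Hence
$$((1-p)\otimes1)W(p\otimes1)=((1-p)\otimes1)\delta(p)W=0.$$
The slices of $W$ are dense in $L^\infty(G)$, so $p$ commutes with
$L^\infty(G)$.
Thus $\delta(p)=p\otimes1$ and $p\in M\cap M'=\C$.

(2). By (1) and (S2), $K(\alpha)$ is a subgroup.
It is normal because $\beta$ preserves $\cC$.
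For $g\in I(\alpha)$, the element $w_g^*u_g\in\cC$ has support $\{g\}$.
The last assertion follows from (1) and (S3).
\end{proof}

\begin{lemma}\label{open}
If $I(\alpha)$ contains an open subgroup of $K(\alpha)$, then
$K(\alpha)=I(\alpha)$ and $\cC=\{w_g^*u_g;\;g\in I(\alpha)\}''$.
In particular, an outer action with discrete support group is strictly outer.
\end{lemma}

\begin{proof}
For a closed subgroup $H\subset I(\alpha)$, set
$B_H=\{w_g^*u_g;\;g\in H\}''$.
Applying Fell's absorption principle to the projective representation
$w_g^*U_g\in M'$, we get $M\rtimes H\cong M\otimes B_H$, and so $\cC_H=B_H$.

Now let $H$ be open in $K(\alpha)$ and $g\in K(\alpha)$.
We take a non-zero $x\in\cC$ supported in $Hg$.
Then $xu_g^*\in M\otimes B_H$ satisfies $axu_g^*=xu_g^*\alpha_g(a)$ for
$a\in M$.
A non-zero slice of it is an element of $M$ with the same property, so
$\alpha_g$ is inner.
Thus $K(\alpha)=I(\alpha)$ and $\cC=\cC_{K(\alpha)}=B_{K(\alpha)}$.
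\end{proof}

The following criterion will be our source of inner automorphisms.

\begin{lemma}\label{integrable}
Let $\kappa_j\in C_c(G)$ be non-negative functions of integral one whose
supports shrink to $e$.
If there exist non-zero $y\in\cC$ and $\zeta\in\cH$ with
$\sup_j\|\delta(y)(\zeta\otimes\kappa_j)\|<\infty$, then $I(\alpha)$ is open
in $G$.
\end{lemma}

\begin{proof}
Let $b=(\omega_\zeta\otimes\id)\delta(y^*y)\in L(G)$.
The sequence $b^{1/2}\kappa_j$ is bounded in $L^2(G)$, and we take a weak
cluster point $\xi$.
Since $b^{1/2}$ commutes with right convolutions, $b^{1/2}f=\xi*f$ for
$f\in C_c(G)$.
Thus the Plancherel weight $\varphi_G$ is finite at $b$.

Recall from \cite{Ha} that $T=(\id\otimes\varphi_G)\circ\delta$ is a faithful
operator valued weight from $N$ to $M$, and that $\psi\circ T$ is the dual
weight of a faithful normal state $\psi$ of $M$.
The element $T(y^*y)$ is invariant under the inner automorphisms of $M$, so
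it is a scalar in $(0,\infty]$.
Its value at $\omega_\zeta$ is $\varphi_G(b)$, so it is finite, and we
normalize it to be $1$.
Then $\Lambda_\psi(a)\mapsto\Lambda_{\psi\circ T}(ya)$ defines an isometric
$M$-$M$ bimodule map $R:L^2(M)\to L^2(N)$.

As an $M$-$M$ bimodule, $L^2(N)$ is the direct integral over $g\in G$ of the
standard bimodule twisted by $\alpha_g$ \cite{Ha}.
For a Borel set $E\subset G$, the operator $R^*1_ER$ is a bimodule
endomorphism of $L^2(M)$, hence a scalar.
These scalars have the form $\int_Ef(g)\,dg$ with a probability density $f$.
Therefore $\|(R\eta)(g)\|^2=f(g)\|\eta\|^2$ almost everywhere for each
$\eta\in L^2(M)$.
By separability, $L^2(M)$ embeds in the fiber at $g$ for almost every $g$
with $f(g)>0$, which means that $\alpha_g$ is inner.
A subgroup containing a set of positive measure is open.
\end{proof}

\section{Commutator Subgroups}
In this section, $G$ is a Lie group with Lie algebra $\fg$.
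We call $y\in\cC$ \textit{smooth} if $g\mapsto\beta_g(y)$ is $C^\infty$ in
norm in the real case, and locally constant in the $p$-adic case.
We denote by $\cD$ the $*$-algebra of smooth elements of $\cC$ with compact
support.
Averaging under $\beta$ over small neighborhoods of $e$, we may take
$x_i\in\cD$ in Lemma \ref{group}, (1).

Compactly supported smooth functions belong to $A(G)$ (see Lemma
\ref{Fourier} for the real case).
By (S1), $\varphi\cdot x$ makes sense for $x\in\cD$ and every function
$\varphi$ that is smooth near $\supp x$.
It belongs to $\cD$, because
\begin{equation}\label{covariance}
\beta_h(\varphi\cdot x)=\varphi^h\cdot\beta_h(x),\qquad
\varphi^h(g)=\varphi(h^{-1}gh).
\end{equation}

If $y\in\cC$ is fixed by a compact open subgroup $H$, it commutes with
$M\rtimes H$.
Hence
\begin{equation}\label{exact}
yx=x\beta_{g^{-1}}(y)\quad\text{whenever }\supp x\subset Hg.
\end{equation}
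The real version of this relation is as follows.

\begin{lemma}\label{pairing}
Let $G$ be a real Lie group of dimension $n$, and set $d=3n+2$.
There exists a bilinear map $N\times C_c^\infty(G,N)\to N$,
$(x,F)\mapsto\langle x,F\rangle$, with the following properties:
\begin{itemize}
\item[$(1)$] $\|\langle x,F\rangle\|\leq C_\Omega\|x\|\|F\|_{C^d}$ for $F$
supported in a compact set $\Omega$.
\item[$(2)$] $\langle x,\varphi y\rangle=(\varphi\cdot x)y$ for
$\varphi\in C_c^\infty(G)$ and $y\in N$, and $\langle x,F\rangle=0$ if $F$
vanishes near $\supp x$.
\item[$(3)$] If $x,y\in\cD$ and $F(k)=\beta_{k^{-1}}(y)$ near $\supp x$,
then $yx=\langle x,F\rangle$.
\end{itemize}
\end{lemma}

\begin{proof}
Using a partition of unity and Fourier series in charts, we write
\begin{equation}\label{series}
F=\sum_i\varphi_iF_i,\qquad F_i=\int_G\psi_i(k)F(k)\,dk.
\end{equation}
Here $i$ runs over finitely many copies of $\Z^n$.
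The functions $\varphi_i,\psi_i$ are supported in a prescribed neighborhood of
$\Omega$ and do not depend on $F$.
Each $C^k$-norm of $\varphi_i$ grows polynomially in $i$,
$\|\varphi_i\|_{A(G)}=O(|i|^{2n+1})$ by Lemma \ref{Fourier}, and
$\|F_i\|=O(|i|^{-k}\|F\|_{C^k})$ for every $k$.
We set $\langle x,F\rangle=\sum_i(\varphi_i\cdot x)F_i$.
This is normal in $x$ and $\langle au_h,F\rangle=au_hF(h)$, so it does not
depend on the choices made.
Now (1) and (2) are clear.

Let $F(k)=\varphi(k)\beta_{k^{-1}}(y)$ with $\varphi\in C_c^\infty(G)$.
The equality $\langle x,F\rangle=y(\varphi\cdot x)$ holds for $x=au_h$, and so
for all $x\in N$.
This proves (3).
\end{proof}

\begin{theorem}\label{derived}
If an action $\alpha$ of a Lie group $G$ on a factor has full support, then so
does its restriction to $L=\overline{[G,G]}$.
\end{theorem}

\begin{proof}
The group $K=K(\alpha|_L)$ is normal in $G$, because $\beta$ preserves
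$\cC_L$.
Suppose that $g,h\in G$ do not commute modulo $K$.
We choose compact neighborhoods $\Omega_1$ of $g$ and $\Omega_2$ of $h$ such
that
\begin{equation}\label{disjoint}
K\Omega_2\Omega_1\cap K(\Omega_1^{-1}\Omega_2\Omega_1)\Omega_1=\emptyset.
\end{equation}
We take $x,y\in\cD$, supported in the interiors of $\Omega_1$ and $\Omega_2$
respectively, with $yx\neq0$.

A character $\chi$ of $G/L$, regarded as a unitary in $L^\infty(G)$,
implements an automorphism $\gamma_\chi$ of $N$ with
$\gamma_\chi(au_k)=\chi(k)au_k$.
It commutes with $\beta$ and with the action of $A(G)$.
We claim that there exist $x_\nu,y_\nu\in\cC$ with
$\sum_\nu\|y_\nu\|\|x_\nu\|<\infty$ and
$\supp y_\nu\subset\Omega_1^{-1}\Omega_2\Omega_1$ such that
\begin{equation}\label{double}
y\gamma_\chi(x)=\sum_\nu y_\nu\gamma_\chi(x_\nu)\quad\text{for all }\chi.
\end{equation}
To see this, we exchange the two factors twice.
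In the real case, Lemma \ref{pairing} and (\ref{series}) give
$$yx=\sum_i(\varphi_i\cdot x)y_i
=\sum_{i,l}(\varphi'_l\cdot y_i)
\int_G\psi'_l(k)\beta_{k^{-1}}(\varphi_i\cdot x)\,dk,$$
where $y_i=\int\psi_i(k)\beta_{k^{-1}}(y)\,dk$, and the $\psi_i$ are
supported in $\Omega_1$.
The estimates following (\ref{series}) give absolute convergence.
The same functions serve for $\gamma_\chi(x)$ in place of $x$, which proves
the claim.
In the $p$-adic case we use (\ref{exact}) for small compact open subgroups,
and the sums are finite.

After rescaling the terms, we may form a bounded row
$\mathbf y=(y,(-y_\nu)_\nu)$ and a bounded column
$\mathbf x=(x,(x_\nu)_\nu)$.
Let $p\in\cC\otimes B(\ell^2)$ be the supremum of the range projections of all
$\gamma_\chi(\mathbf x)$.
Then $p\mathbf x=\mathbf x$, and $\mathbf yp=0$ by (\ref{double}).
The matrix entries of $p$ are fixed by every $\gamma_\chi$, so they are
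supported in $\bigcap_\chi\ker\chi=L$.
By (S3), they belong to $\cC_L\subset M\rtimes K$.
Hence $p$ commutes with every $F\in L^\infty(K\backslash G)$, and
$$\mathbf yF\mathbf x=\mathbf yFp\mathbf x=\mathbf ypF\mathbf x=0.$$

Let $F$ be the characteristic function of $K\Omega_1$.
By (S4) and (\ref{disjoint}), the two sides of $yFx=\sum_\nu y_\nu Fx_\nu$
have orthogonal ranges.
Thus $yFx=0$.
On vectors supported near $e$ we have $Fx=x$, so $yx$ annihilates all such
vectors.
Since $yx$ commutes with right translations, $yx=0$, a contradiction.
Therefore $G/K$ is abelian and $K=L$.
\end{proof}

The commutator subgroup of a real Lie group need not be closed, and we shall
pass to the universal cover for this reason.

\begin{lemma}\label{cover}
Let $\iota:\widetilde G\to G$ be a covering homomorphism of connected real Lie
groups.
If $\alpha$ has full support, so does $\alpha\circ\iota$.
\end{lemma}

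\begin{proof}
Let $s$ be the local inverse of $\iota$ near $e$.
We take a unit vector $\kappa\in C_c^\infty(G)\subset L^2(G)$ supported close
to $e$, and set $\varphi(g)=\langle\lambda_g\kappa,\kappa\rangle$.
The isometry
$$R:L^2(\widetilde G)\to L^2(G)\otimes L^2(\widetilde G),\qquad
(R\xi)(h,k)=\kappa(h)\xi(s(h)k),$$
satisfies $R^*(\lambda_g\otimes1)R=\varphi(g)\lambda_{s(g)}$.
Compression by $1\otimes R$ therefore gives a normal $M$-bimodule map
$\Psi:M\rtimes G\to M\rtimes\widetilde G$ with
$\Psi(au_g)=\varphi(g)au_{s(g)}$.
Exchanging the two groups and using $\kappa\circ\iota$ near $e$, we get a map
$\Psi'$ with $\Psi'\Psi(x)=\varphi^2\cdot x$.
So if $x\in\cC$ is non-zero and supported close to $e$, then $\Psi(x)$ is
non-zero, commutes with $M$, and is supported in $s(\supp x)$.
Thus $K(\alpha\circ\iota)$ contains a neighborhood of $e$.
\end{proof}

\section{Perfect Lie Groups}
This section is devoted to the proof of the following theorem.

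\begin{theorem}\label{perfect}
Let $G$ be a Lie group whose Lie algebra satisfies $\fg=[\fg,\fg]$.
If an action $\alpha$ of $G$ on a factor has full support, then $I(\alpha)$ is
open in $G$.
\end{theorem}

We may assume $\fg\neq0$, and we may replace $G$ with an open subgroup.
We treat the $p$-adic case first, since there the argument involves no error
terms.

\subsection{The $p$-adic case}
We may assume that $G$ is a uniform pro-$p$ group \cite{DDMS}.
The subgroups $G_m=G^{p^m}$ are open and normal and form a basis at $e$.
They satisfy $[G_r,G_s]\subset G_{r+s}$, and $G_1$ is the Frattini subgroup.
Since $\fg$ is perfect, the Campbell-Hausdorff formula and successive
approximation give an integer $c\geq0$ such that
\begin{equation}\label{padic}
G_{2r+c}\subset\overline{[G_r,G_r]}\quad\text{for all large }r.
\end{equation}
We choose one element of $\cD$ supported in each coset of $G_1$, in such a
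way that their product $y$ is non-zero.

Let $m$ be so large that these elements belong to the fixed point algebra
$R_m=\cC^{G_m}$.
This algebra is graded by $G/G_m$ through supports.
By (\ref{exact}), its component $Z_m$ of degree $e$ is central in $R_m$.
So the initial and final projections of a homogeneous element coincide and
belong to $Z_m$.
By polar decomposition and maximality, there is a largest projection
$f_g\in Z_m$ that supports a partial isometry of degree $g$, and
$f_gf_h\leq f_{gh}$.
We set $e_m=\prod_{g\in G/G_m}f_g$, which is $\beta$-invariant.

The element $y$ is a sum of products of homogeneous elements whose degrees
meet every coset of $G_1$, and hence generate $G/G_m$.
Thus $y=ye_m$.
We choose unitaries $v_g\in R_me_m$ of degree $gG_m$.
By (\ref{exact}), $\beta_g=\Ad v_g$ on $R_me_m$.
In particular, $\beta$ is trivial on $Z_me_m$.

Given a large integer $k$, we now set
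$$s=\lfloor(k-c)/2\rfloor,\qquad r=\lfloor(s-c)/2\rfloor,\qquad m=r+s.$$
Then $m\leq2s\leq k<s+m$.
We claim that $v_a$ is fixed by $G_s$ for every $a\in G_s$.
By (\ref{padic}), $v_a$ is a product of commutators of the unitaries $v_g$,
$g\in G_r$, up to a unitary of $Z_me_m$.
For $h\in G_s$ and $g\in G_r$, we have $hgh^{-1}\in gG_m$.
So $\beta_h$ multiplies $v_g$ by a central unitary and fixes these
commutators, which proves the claim.

Let $\xi$ be a character of the abelian group $G_m/G_{k+1}$ that is
non-trivial on $G_k$.
It is invariant under conjugation by $G_s$.
By (\ref{padic}), there exist $a,b\in G_s$ with
$\xi(b^{-1}a^{-1}ba)\neq1$.
We define $\varphi(bl)=\xi(l)$ for $l\in G_m$, and set $z=\varphi\cdot v_b$.
By (\ref{covariance}),
$$\beta_h(z)=\xi(b^{-1}h^{-1}bh)z,\quad h\in G_s,$$
and in particular $z\in R_m$.
Applying (\ref{exact}) in two ways, we get
$$v_az=\beta_a(z)v_a,\qquad zv_a=\beta_b(v_a)z=v_az.$$
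Hence $zv_a=0$.
Since $z^*z=\xi\cdot e_m$, this gives $(\xi\cdot e_m)e_m=0$.

Let $\kappa_k$ be the characteristic function of $G_k$ divided by its measure,
and let $q_k=\lambda(\kappa_k)$.
As $\xi$ was arbitrary, we have shown
$\delta(e_m)(e_m\otimes(q_{k+1}-q_k))=0$.
It follows that $\delta(y)(y^*\zeta\otimes(\kappa_{k+1}-\kappa_k))=0$ for all
large $k$ and all $\zeta\in\cH$.
Lemma \ref{integrable} now proves Theorem \ref{perfect} in the $p$-adic case.

\subsection{Asymptotic calculus}
For the rest of the section, $G$ is a connected real Lie group with
$\fg=[\fg,\fg]$.
We fix a right invariant Riemannian metric and a basis $E_1,\dots,E_n$ of
$\fg$.
For $x\in\cD$, we set $D_ix=\frac{d}{ds}\beta_{\exp sE_i}(x)|_{s=0}$.

We also fix a sequence $t=(t_j)$ tending to $\infty$ and a free ultrafilter
$\omega$.
\textit{Group elements, operators, vectors and functions are now allowed to be
sequences indexed by $j$, and we omit the index.}
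Exponents are fixed real numbers.
Sequences in $G$ are always relatively compact, limits are taken along
$\omega$, and each estimate is required to hold on a set in $\omega$.
For a sequence $x$ in a normed space, we set
$$\deg x=\lim_{j\to\omega}\frac{\log\|x_j\|}{\log t_j},$$
and call $x$ \textit{negligible} if $\deg x=-\infty$.

Suppose that a non-negligible sequence is a sum of polynomially many terms, or
an integral with respect to a measure of polynomially bounded mass.
Choosing for each $j$ a term of at least average size, we obtain another
non-negligible sequence.
We refer to this operation as \textit{selection}.

\begin{definition}
For $r\geq0$, we denote by $\cF(r)$ the set of sequences $x$ in $\cD$, with
supports in a fixed compact set, such that
$$\|D_{i_1}\cdots D_{i_k}x\|=O(t^{rk})\quad
\text{for all }k\geq0\text{ and }i_1,\dots,i_k.$$
For $a>0$ and a sequence $g$ in $G$, we denote by $S(g;a,r)$ the set of those
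$x\in\cF(r)$ whose support lies within distance $O(t^{-a})$ of $g$.
A \textit{symbol of scale $a$ at $g$} is a sequence of smooth functions whose
derivatives of each order $k\geq0$ are $O(t^{ak})$ on every ball of radius
$O(t^{-a})$ about $g$.
\end{definition}

The set $\cF(r)$ is a $*$-algebra over the bounded scalar sequences.
It is stable under $t^{-r}D_i$, under $\beta_k$ for sequences $k$ in $G$, and
under sequences of multipliers that are bounded in $C^\infty(G)$.
The operators $D_i$ do not increase supports.

\begin{lemma}\label{cut}
Let $a>0$, $0\leq s\leq a$ and $r\geq a-s$.
\begin{itemize}
\item[$(1)$] If $\dist(g,e)=O(t^{-s})$, then $S(g;a,r)$ is stable under
symbols of scale $a$ at $g$.
\item[$(2)$] Let $x\in\cF(r)$ be supported within $O(t^{-s})$ of $e$.
Then $x$ is a sum of polynomially many terms such that every choice of one
term for each $j$ gives an element of $S(g;a,r)$ with $g_j\in\supp x_j$.
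\end{itemize}
\end{lemma}

\begin{proof}
Let $\varphi$ be a symbol of scale $a$ at $g$, supported within $O(t^{-a})$ of
$g$, where $\dist(g,e)=O(t^{-s})$.
Lemma \ref{Fourier} gives $\|\varphi\|_{A(G)}=O(1)$.
Differentiating (\ref{covariance}), we get
\begin{equation}\label{Leibniz}
D_i(\varphi\cdot x)=\varphi\cdot D_ix+(E_i^\sharp\varphi)\cdot x,
\end{equation}
where the vector field $E_i^\sharp$ vanishes at $e$.
Hence $t^{s-a}E_i^\sharp\varphi$ is a symbol of the same kind, and
$\varphi\cdot\cF(r)\subset S(g;a,r)$ by induction.
A cutoff now gives (1), and a partition of unity at scale $t^{-a}$ gives (2).
\end{proof}

The \textit{coordinates at $g$} are the functions $q_i$ defined near $g$ by
$q_i(g\exp\sum_lQ_lE_l)=Q_i$.

\begin{lemma}\label{expansion}
Let $x\in S(g;a,r')$ and $y\in\cF(r)$ with $r<a$, and let $q_i$ be the
coordinates at $g$.
Then for every $P>d$,
$$yx=\sum_{k<P}\frac{(-1)^k}{k!}\sum_{i_1,\dots,i_k}
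((q_{i_1}\cdots q_{i_k})\cdot x)\,D_{i_1}\cdots D_{i_k}\beta_{g^{-1}}(y)
+O(t^{ad-(a-r)P}).$$
\end{lemma}

\begin{proof}
We apply Lemma \ref{pairing} to
$F(g\exp Q)=\beta_{\exp(-Q)}\beta_{g^{-1}}(y)$, multiplied by a cutoff at
scale $t^{-a}$.
The Taylor polynomial in $Q$ gives the sum.
For $k\leq d$, the $k$-th derivatives of the Taylor remainder are
$O(t^{ak-(a-r)P})$ on the support of the cutoff.
\end{proof}

For a set $\cE$ of sequences, we write $z\in t^c[\cE]$ if, for every $P$, the
sequence $z$ agrees up to $O(t^{-P})$ with a finite linear combination of
members of $\cE$ with scalar coefficients $O(t^c)$.
In this case,
$$\deg\Phi(z)\leq c+\sup_{z'\in\cE}\deg\Phi(z')$$
for every polynomially bounded sequence $\Phi$ of linear maps.
Products of sets are taken elementwise.

\subsection{Passage to small scales}
Let $V$ and $\rho_0$ be as in Lemma \ref{SK}, and cover $V$ by open balls
$O_1,\dots,O_m$ of radius $\rho_0/2$.
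We denote by $\cY(r)$ the set of finite products of elements of $\cF(r)$ in
which, for each $i=1,\dots,m$, some factor is supported in a fixed compact
subset of $O_i$.
Note that $\cF(r)\cY(r)\subset\cY(r)\subset\cF(r)$.

\begin{lemma}\label{transport}
Let $0<r<c<a$.
Let $\cB\subset S(e;a,r)$ be a module over the bounded scalar sequences that
is stable under $t^{-r}D_i$ and $t^aq_i$, where $q_i$ are the coordinates at
$e$.
Let $\Phi$ be a polynomially bounded sequence of linear maps from $\cC$ to a
normed space.
Assume that $\Phi(bY)$ is not negligible for some $b\in\cB$ and $Y\in\cY(c)$.
Then for every sequence $k$ in $V$, there exist $b'\in\cB$ and $Y'\in\cY(c)$
such that $\Phi(\beta_k(b')Y')$ is not negligible.
\end{lemma}

\begin{proof}
By Lemma \ref{cut}, (2) with $s=0$ and selection, we may assume that
$Y=y_1\cdots y_l$ with $y_i\in S(h_i;c,c)$, and that every product of this
form belongs to $\cY(c)$.
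For each $j$, every point of $V$ lies within $\rho_0$ of one of the points
$h_{i,j}$.
Lemma \ref{SK} gives a path from $e$ to a point $k^*_j$ with
$\dist(k^*_j,k_j)\leq t_j^{-\log t_j}$, each step of which is a left
multiplication by some $h_{i,j}^{\pm1}$.
These paths stay in a compact set, and their lengths are bounded by a power of
$\log t_j$.

For a sequence $g$ of points of the paths and $0\leq i\leq l$, we set
$$F_i(g)=\Phi(y_1\cdots y_i\,\beta_g(b)\,y_{i+1}\cdots y_l).$$
Let $\mu$ be the supremum of $\deg F_i(g)$ over all such $g$ and $i$, all
$b\in\cB$, and all choices of factors $y_\nu\in S(h_\nu;c,c)$.
By our assumptions, $\mu$ is finite.

The module $\beta_g(\cB)$ has the same stability properties as $\cB$, since
conjugation acts linearly on the $E_i$ and on the $q_i$.
Lemmas \ref{expansion} and \ref{cut}, (1) therefore give
\begin{align*}
y_i\beta_g(b)-\beta_g(b)y_i&\in t^{c-a}[\beta_g(\cB)\,S(h_i;c,c)],\\
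\beta_g(b)y_i-y_i\beta_{h_i^{-1}g}(b)&\in
t^{r-c}[S(h_i;c,c)\,\beta_{h_i^{-1}g}(\cB)].
\end{align*}
Let $\varepsilon=\min(a-c,c-r)$.
The first relation implies $\deg(F_i(g)-F_0(g))\leq\mu-\varepsilon$.
Combined with the second, it implies
$$\deg(F_0(g)-F_0(h_i^{-1}g))\leq\mu-\varepsilon$$
whenever both $g$ and $h_i^{-1}g$ lie on the paths.
We sum these differences along the paths.
The number of steps has degree $0$, and the index $i$ of the largest step is
constant on a set in $\omega$.
Hence, for all choices of the data,
$$\deg(F_i(g)-F_0(k^*))\leq\mu-\varepsilon.$$
We choose the data so that $\deg F_i(g)>\mu-\varepsilon$.
Then $F_0(k^*)$ is not negligible.
Since $\beta_k(b)-\beta_{k^*}(b)$ is negligible, the lemma follows.
\end{proof}

In the next two statements, $\pi$ is a representation of $\cC$ on a Hilbert
space and $\zeta$ is a polynomially bounded sequence of vectors.
We call a sequence $x$ in $\cC$ \textit{visible} if $\pi(x)\zeta$ is not
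negligible.
If $x'x$ is visible and $x'$ is polynomially bounded, then $x$ is visible.

\begin{lemma}\label{step}
Let $x\in S(g;a,r)$ with $\dist(g,e)=O(t^{-s})$, $s\geq0$.
Let $0<r'<c<a$, and set $a'=\min(a,r'+s)$.
Assume that $xY$ is visible for some $Y\in\cY(c)$.
Then for every sequence $k$ in $V$, there exist
$$x'\in S(gkg^{-1}k^{-1};a',r),\qquad Y'\in\cY(\max(c,r))$$
such that $x'Y'$ is visible.
\end{lemma}

\begin{proof}
We take a non-negative $\theta_0\in C_c^\infty(\fg)$ with $\theta_0(0)>0$, and
set $\theta(\exp Q)=t^{nr'}\theta_0(t^{r'}Q)$ and
$$b=\int_G\theta(h)\beta_h(x^*x)\,dh.$$
Derivatives of $b$ can be put on $\theta$, so $b\in S(e;a,r')$.
The non-negative function $h\mapsto\|\pi(\beta_h(x)Y)\zeta\|^2$ has a
polynomially bounded derivative near $e$, and its value at $e$ is not
negligible.
Hence $\langle\pi(bY)\zeta,\pi(Y)\zeta\rangle$ is not negligible.
By the Cauchy-Schwarz inequality, $bY$ is visible, and then so is $b^2Y$.

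Let $\cB$ be the smallest module containing $b$ that is stable under
$t^{-r'}D_i$ and $t^aq_i$, with the coordinates at $e$.
It lies in $S(e;a,r')$ by Lemma \ref{cut}, (1).
Applying Lemma \ref{transport} to $\Phi(z)=\pi(bz)\zeta$, we find $b'\in\cB$
and $Y''\in\cY(c)$ such that $b\beta_k(b')Y''$ is visible.

The element $b'$ is a finite sum of integrals
$\int\theta'(h)\beta_h(\varphi\cdot(x^*x))\,dh$.
Here $\theta'$ is polynomially bounded and supported within $O(t^{-r'})$ of
$e$, and $\varphi\in C_c^\infty(G)$ is a fixed function, equal near $e$ to a
monomial in the $q_i$.
Near a compact set containing the supports of the $x_j$, Fourier series give
$$\varphi(g_1^{-1}g_2)=\sum_\nu c_\nu\overline{\varphi_\nu(g_1)}\psi_\nu(g_2),$$
with $\sum_\nu|c_\nu|<\infty$ and with $\varphi_\nu,\psi_\nu$ bounded in
$C_c^\infty(G)$.
Then
$$\varphi\cdot(x^*x)=\sum_\nu c_\nu(\varphi_\nu\cdot x)^*(\psi_\nu\cdot x),$$
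as one checks, after inserting cutoffs, on pairs of elements of the form
$au_g$ and extends by separate normality.

By selection, we obtain a visible product
$$x_1^*\,x_2\,\beta_k(x_3)^*\,\beta_k(x_4)\,Y'',$$
where each $x_i$ has the form $\beta_h(\psi\cdot x)$ with
$\dist(h,e)=O(t^{-r'})$ and $\psi$ bounded in $C^\infty(G)$.
Since $\dist(hgh^{-1},g)=O(t^{-r'-s})$, we have $x_i\in S(g;a',r)$.
We discard $x_1^*$, and set $x'=x_2\beta_k(x_3)^*$ and $Y'=\beta_k(x_4)Y''$.
\end{proof}

Let $O_0$ be the open set of Lemma \ref{regular}.
Since $\alpha$ has full support, there exist $y_i\in\cD$ supported in $O_i$
such that
$$y=y_0y_1\cdots y_m\neq0.$$
We fix these elements, which do not depend on $j$.

\begin{proposition}\label{small}
Assume that $y$ is visible, and let $\ell\in\fg^*$ be non-zero.
Then there exist a sequence $X=O(t^{-8})$ in $\fg$ with
$\lim t^8\ell(X)\neq0$ and a visible element of $S(\exp X;10,6)$.
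\end{proposition}

\begin{proof}
Let $Y=y_1\cdots y_m\in\cY(0)$.
Cutting $y_0$ by Lemma \ref{cut}, (2), we find $x\in S(g;6,6)$ with $xY$
visible and $g_\infty=\lim g\in O_0$.
By Lemma \ref{regular}, there exist $Z,Z'\in\fg$ such that
$$\ell([Z_1,Z'])\neq0,\qquad Z_1=(\Ad g_\infty-1)Z.$$

We apply Lemma \ref{step} with $s=0$, $r'=5$, $c=11/2$ and
$k=\exp(t^{-4}Z)$.
This gives a visible product $x'Y'$ with $Y'\in\cY(6)$ and $x'\in S(g';5,6)$,
where $\lim t^4\log g'=Z_1$.
The support of $x'$ lies within $O(t^{-4})$ of $e$.
By Lemma \ref{cut}, (2) with $s=4$ and $a=10$, we may therefore replace $x'$
with an element of $S(g'';10,6)$, where again $\lim t^4\log g''=Z_1$.

We apply Lemma \ref{step} once more, with $s=4$, $r'=6$, $c=7$ and
$k=\exp(t^{-4}Z')$.
This gives a visible product $x''Y''$ with $Y''\in\cF(7)$ and
$x''\in S(\exp X;10,6)$, where $\lim t^8X=[Z_1,Z']$.

Finally, $x''$ belongs to $S(e;8,6)$, so Lemma \ref{expansion} applies to
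$Y''^*x''^*$ with $g=e$.
Taking adjoints, we see that $\varphi\cdot x''$ is visible for some monomial
$\varphi$ in the coordinates at $e$.
This element belongs to $S(\exp X;10,6)$.
\end{proof}

\subsection{Square integrability}
For $\eta\in\fg^*$, we define a function near $e$ by
$e_\eta(\exp Q)=e^{\sqrt{-1}\,\eta(Q)}$.

\begin{lemma}\label{resonance}
Let $X,X'=O(t^{-8})$ be sequences in $\fg$ and $\eta=O(t^{15})$ a sequence in
$\fg^*$, with $\lim t\,\eta([X,X'])\neq0$.
Then $(e_\eta\cdot x')x$ is negligible for all $x\in S(\exp X;10,6)$ and
$x'\in S(\exp X';10,6)$.
\end{lemma}

\begin{proof}
Let $\cX=S(\exp X;10,6)$ and $\cZ=t^{-15d}e_\eta\cdot S(\exp X';10,6)$.
The elements of $\cZ$ are bounded by Lemma \ref{Fourier}.
Let $q_i$ be the coordinates at $e$, and write $X=\sum_iX_iE_i$.
By Lemma \ref{cut}, (1), both $\cX$ and $\cZ$ are stable under $t^8q_i$.
We have
$(E_i^\sharp e_\eta)(\exp Q)=-\sqrt{-1}\,\eta([E_i,Q])e_\eta(\exp Q)$.
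So the same lemma and (\ref{Leibniz}) show that, for $x\in\cX$ and $z\in\cZ$,
\begin{equation}\label{leading}
q_i\cdot x-X_ix\in t^{-10}\cX,\qquad
D_iz+\sqrt{-1}\,\eta([E_i,X'])z\in t^6\cZ.
\end{equation}
In particular, $\cZ$ is stable under $t^{-7}D_i$.
Thus $\cZ\subset S(e;8,7)$ and $\cX\subset S(e;8,6)$.

We expand $xz$ and $zx$ by Lemma \ref{expansion}.
In the second expansion, we evaluate the first order term by (\ref{leading}).
The result is
$$xz-zx\in t^{-2}[\cZ\cX],\qquad
zx-xz-\sqrt{-1}\,\eta([X,X'])xz\in t^{-2}[\cX\cZ].$$
Let $\mu\leq0$ be the supremum of the degrees of the elements of
$\cX\cZ\cup\cZ\cX$.
Adding the two relations and using $\deg\eta([X,X'])=-1$, we get
$\deg xz\leq\mu-1$.
The first relation then gives $\deg zx\leq\mu-1$.
Hence $\mu=-\infty$.
\end{proof}

\begin{proposition}\label{decay}
Let $\chi\in C_c^\infty(G)$ be supported in a small neighborhood of $e$, and
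let $\zeta_0\in\cH$.
Then, as a function of $\xi\in\fg^*$,
$$\|\delta(y)(y^*\zeta_0\otimes\chi e_\xi)\|$$
decreases faster than any power of $|\xi|$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence $\xi\to\infty$ along which these vectors are not
negligible, where we take $t=|\xi|^{1/15}$.
By a partition of unity and selection, we may replace $\chi e_\xi$ with
$\kappa=\varphi e_\xi$.
Here $\varphi$ is a symbol of scale $8$ at a sequence $h$ in $\supp\chi$,
supported within $O(t^{-8})$ of $h$.
Let $\eta\in\fg^*$ be the differential at $0$ of
$Q\mapsto\xi(\log(\exp(-Q)h))$.
Then $\eta_\infty=\lim t^{-15}\eta$ exists and is not zero.
Since $\fg$ is perfect, $\eta_\infty([Z,\cdot\,])\neq0$ for some $Z\in\fg$.

We apply Proposition \ref{small} to this functional, the representation
$\delta$, and the vectors $y^*\zeta_0\otimes\kappa$.
We obtain $x'\in S(\exp X';10,6)$ such that
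$\delta(x')(y^*\zeta_0\otimes\kappa)$ is not negligible, and such that
$X'_\infty=\lim t^8X'$ satisfies $\eta_\infty([Z,X'_\infty])\neq0$.
As an element of $L^2(G,\cH)$, this vector is the function
$$h'\mapsto(f_{h'}\cdot x')y^*\zeta_0,\qquad f_{h'}(g)=\kappa(g^{-1}h'),$$
which is supported within $O(t^{-8})$ of $h$.
We select $h'$ so that its value is not negligible.

For $Q=O(t^{-8})$, the function $\xi(\log(\exp(-Q)h'))-\eta(Q)$ has first
derivatives $O(t^7)$ and higher derivatives $O(t^{15})$.
Hence $f_{h'}$ is the product of $e_\eta$ and a symbol of scale $8$ at $e$.
By Lemma \ref{cut}, (1),
$$z:=f_{h'}\cdot x'\in e_\eta\cdot S(\exp X';10,6).$$

Since $zy^*$ is not negligible, there exist unit vectors $\zeta_1$ such that
$yz^*\zeta_1$ is not negligible.
We apply Proposition \ref{small} again, now to the functional
$\eta_\infty([\,\cdot\,,X'_\infty])$, the identity representation, and the
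vectors $z^*\zeta_1$.
We obtain $x\in S(\exp X;10,6)$ such that $xz^*$ is not negligible and
$\lim t\,\eta([X,X'])\neq0$.
But $x^*\in S(\exp(-X);10,6)$, so $zx^*$ is negligible by Lemma
\ref{resonance}.
This is a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{perfect}]
We choose $\zeta_0$ with $y^*\zeta_0\neq0$, and $\chi$ equal to $1$ near $e$.
If $\kappa\in C_c^\infty(G)$ is supported where $\chi=1$, Fourier inversion on
$\fg$ gives $\kappa=\int\widehat\kappa(\xi)\chi e_\xi\,d\xi$ with
$|\widehat\kappa|\leq C\|\kappa\|_1$.
By Proposition \ref{decay},
$\|\delta(y)(y^*\zeta_0\otimes\kappa)\|\leq C'\|\kappa\|_1$.
Lemma \ref{integrable} completes the proof.
\end{proof}

\section{Strictly Outer Actions}

\subsection{Semisimple groups}

\begin{theorem}[Automatic Strict Outerness]\label{semisimple}
Let $G$ be a real or $p$-adic Lie group with semisimple Lie algebra, and let
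$\alpha$ be an action of $G$ on a factor $M$.
Then $I(\alpha)$ is closed, and
$$M'\cap(M\rtimes_\alpha G)=\{w_g^*u_g;\;g\in I(\alpha)\}''.$$
In particular, $\alpha$ is strictly outer if and only if it is outer.
\end{theorem}

\begin{proof}
The Lie algebra of $K(\alpha)$ is an ideal of a semisimple Lie algebra, and so
it is perfect.
We apply Theorem \ref{perfect} to the restriction of $\alpha$ to $K(\alpha)$,
and then Lemma \ref{open}.
\end{proof}

\begin{theorem}\label{converse}
For a real Lie group $G$, the following are equivalent:
\begin{itemize}
\item[$(1)$] The Lie algebra of $G$ is semisimple.
\item[$(2)$] Every outer action of $G$ on a factor is strictly outer.
\end{itemize}
\end{theorem}

\begin{proof}
It remains to construct a counterexample to (2) when (1) fails.
In this case, $G$ has a non-trivial closed connected abelian normal subgroup
$V$.
Its dual $\widehat V$ is not compact.
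Let $\Gamma=\widehat V\rtimes(G/V)$.
By \cite{V2}, $G$ and $\Gamma$ have strictly outer actions on factors $P_1$
and $P_2$ respectively.
Let $(X,\mu)$ be the Gaussian $\Gamma$-space of the regular representation.
It is mixing, so $\widehat V$ has no non-constant eigenfunctions on $X$.
The group $\widehat V\rtimes G$ acts diagonally on
$$Q=L^\infty(X,\mu)\otimes(P_1\rtimes V)\otimes P_2,$$
where $\widehat V$ acts on the middle factor by the dual action, and $G$ acts
on it by conjugation in $P_1\rtimes G$.
Let $\alpha$ be the resulting action of $G$ on $M=Q\rtimes\widehat V$.
We denote by $v_g$, $g\in V$, the canonical unitaries of $P_1\rtimes V$.

Suppose that a non-zero $a\in M$ satisfies $ax=\alpha_g(x)a$ for all $x\in M$.
Implementing the action on the first two tensor components on a Hilbert space
$\cH_1$, we regard $M$ as a subalgebra of
$B(\cH_1)\otimes(P_2\rtimes\widehat V)$.
By strict outerness on $P_2$, each slice of $a$ in $P_2\rtimes\widehat V$ is a
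multiple of the canonical unitary of $gV\in\Gamma$.
Hence $g\in V$ and the slices are scalars, so that $a\in Q$.
On $Q$ we have $\alpha_g=\Ad v_g$, and thus $a=fv_g$ with
$f\in Z(Q)=L^\infty(X,\mu)$.
Since $\alpha_g$ fixes the unitaries implementing $\widehat V$, the element
$a$ is $\widehat V$-invariant.
So $f$ is an eigenfunction of $\widehat V$ with eigenvalue $g^{\pm1}$, which
forces $g=e$ and $a\in\C$.
This shows that $M$ is a factor and $\alpha$ is outer.

On the other hand, the cocycle perturbation $\Ad v_g^*\circ\alpha_g$,
$g\in V$, is the dual action on $Q\rtimes\widehat V$, up to inversion.
By Takesaki duality, $M\rtimes V$ has center isomorphic to $L^\infty(X,\mu)$.
This center lies in $M'\cap(M\rtimes G)$.
\end{proof}

\subsection{General groups}

\begin{theorem}\label{solvable}
Let $\alpha$ be an action of a Lie group $G$ on a factor, and let
$\mathfrak p$ be the stable term of the derived series of the Lie algebra of
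$K(\alpha)$.
Then $\alpha_{\exp X}$ is inner for all sufficiently small
$X\in\mathfrak p$.
In particular, if $\alpha$ is outer, the Lie algebra of $K(\alpha)$ is
solvable.
\end{theorem}

\begin{proof}
In the real case, let $H_0$ be the universal cover of the identity component
of $K(\alpha)$, and set $H_{i+1}=[H_i,H_i]$.
These subgroups are closed and simply connected.
In the $p$-adic case, let $H_0$ be a uniform open subgroup of $K(\alpha)$, and
let $H_{i+1}$ be a uniform open subgroup of $\overline{[H_i,H_i]}$.
In both cases, the Lie algebras of the $H_i$ form the derived series.
By Lemma \ref{group}, Lemma \ref{cover} and Theorem \ref{derived}, the action
of each $H_i$ has full support.
We apply Theorem \ref{perfect} to $H_i$ for large $i$.
\end{proof}

\begin{theorem}\label{criterion}
Let $\alpha$ be an outer action of a locally compact group $G$ on a factor
$M$.
Then $\alpha$ is strictly outer if and only if its restriction to every
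subgroup in the following class is strictly outer:
\begin{itemize}
\item[$(1)$] the closed connected abelian normal subgroups, when $G$ is a real
Lie group;
\item[$(2)$] the compact abelian subgroups, when $G$ is a $p$-adic Lie group;
\item[$(3)$] the closed subgroups with relatively compact commutator subgroup,
when $G$ is arbitrary.
\end{itemize}
\end{theorem}

\begin{proof}
Strict outerness passes to closed subgroups, so only sufficiency needs proof.

(1), (2). Suppose that $\alpha$ is not strictly outer.
By Lemma \ref{open} and Theorem \ref{solvable}, the Lie algebra of $K(\alpha)$
is non-zero and solvable.
In case (1), let $V$ be the last non-trivial term of the closed derived series
of the identity component of $K(\alpha)$.
It is connected, abelian, and normal in $G$.
In case (2), let $V$ be the last non-trivial group $H_i$ in the preceding
proof, which is compact and abelian.
By Theorem \ref{derived}, $\alpha|_V$ has full support, and so it is not
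strictly outer.

(3). By the Gleason-Yamabe theorem \cite{MZ}, there are an open subgroup
$H\subset G$ and a compact normal subgroup $C\subset H$ such that $H/C$ is a
real Lie group.
By Lemma \ref{open}, it suffices to show $\cC_H=\C$.
By assumption $\cC_C=\C$, and in particular $M\rtimes C$ is a factor.

We first claim that a non-zero $x\in\cC_H$ supported in a single coset of $C$
is a scalar.
Indeed, $x^*x$, $xx^*$ and $x^*(\varphi\cdot x)$ belong to $\cC_C=\C$, so
$\varphi\cdot x\in\C x$ for all $\varphi\in A(H)$.
Hence the support of $x$ is a single point $h$, and $x\in Mu_h$.
Outerness gives $h=e$, and the claim follows.

The projection $f=\int_Cu_c\,dc$ commutes with $u_H$ and with $L^\infty(H/C)$.
For a closed subgroup $L$ between $C$ and $H$, reduction by $f$ therefore
turns the inclusion $M\rtimes C\subset M\rtimes L$ into
$M^C\subset M^C\rtimes(L/C)$.
Thus $M^C$ is a factor, and $x\mapsto xf$ gives an isomorphism
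$$(\cC_L)^C=(M\rtimes C)'\cap(M\rtimes L)\cong(M^C)'\cap(M^C\rtimes(L/C)),$$
which respects the action of $A(L/C)$.
By the claim, the action of $H/C$ on $M^C$ is outer.
By assumption, its restriction to every closed abelian subgroup $L/C$ is
strictly outer.
So (1) gives $(\cC_H)^C=\C$.

Now $C$ acts ergodically on $\cC_H$, and the spectral subspaces are finite
dimensional \cite{HLS}.
By (\ref{covariance}), they are invariant under $A(H/C)$.
Non-zero elements with disjoint supports are linearly independent, so an
element of a spectral subspace is supported in finitely many cosets of $C$.
It is therefore a finite sum of elements supported in single cosets, and the
claim shows that it is a scalar.
Thus $\cC_H=\C$.
\end{proof}

\subsection{Applications}

\begin{corollary}
Let $F$ be a local field of characteristic zero and $n\geq2$.
An action of $PSL_n(F)$ on a factor either consists of inner automorphisms or
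is strictly outer.
Every non-trivial action on a $\mathrm{II}_1$ factor is strictly outer.
\end{corollary}

\begin{proof}
The group is simple, so the first statement follows from Theorem
\ref{semisimple}.
An action by inner automorphisms on a II$_1$ factor $M$ gives a Borel, hence
continuous, homomorphism into $U(M)/\T$.
The latter group has a bi-invariant metric.
Since a unipotent element has conjugates tending to $e$, it lies in the
kernel, and so the action is trivial.
\end{proof}

\begin{corollary}
A compact $p$-adic Lie group with semisimple Lie algebra, for example
$SL_n(\Z_p)$, has exactly one outer action on the AFD $\mathrm{II}_1$ factor
up to conjugacy.
\end{corollary}

\begin{proof}
Strictly outer actions of compact groups are minimal
\cite[Proposition 6.2]{V1}.
On the AFD II$_1$ factor, they exist \cite{V2} and are unique up to conjugacy
\cite{MT}.
\end{proof}

The last corollary is a non-compact counterpart of \cite[Corollary 5.14]{I}.

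\begin{corollary}
Let $G$ be a Lie group with semisimple Lie algebra, trivial center, and dense
commutator subgroup.
If $\alpha$ is an outer action of $G$ on a factor $M$ of type
$\mathrm{III}_\lambda$, $0<\lambda\leq1$, then $M\rtimes_\alpha G$ is a factor
of type $\mathrm{III}_\lambda$.
\end{corollary}

\begin{proof}
Theorem \ref{semisimple} shows that $M\rtimes G$ is a factor.
If $\lambda=1$, let $\psi$ be a faithful normal state and $T=0$.
Otherwise, let $\psi$ be a generalized trace and $T=-2\pi/\log\lambda$.
Then $\widehat M=M\rtimes_{\sigma^\psi}(\R/T\Z)$ is a factor.
Since $G$ has no non-trivial characters, it is unimodular and $\alpha$ has
trivial Connes-Takesaki module.
So $\alpha$ extends canonically to an action $\alpha'$ on $\widehat M$
commuting with the dual action \cite[Propositions 2.1, 4.5]{I}.
By the formula for the modular automorphism group of the dual weight
\cite{Ha}, that group factors through $\R/T\Z$, and the corresponding crossed
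product of $M\rtimes G$ is $\widehat M\rtimes_{\alpha'}G$.

If $\alpha'_g=\Ad w$, then $w$ is an eigenvector of the dual action.
Hence $\alpha_g$ is a modular automorphism up to an inner one, and is central
in $\mathrm{Out}(M)$.
As $\alpha$ is outer and $G$ has trivial center, $g=e$.
By Theorem \ref{semisimple}, $\widehat M\rtimes_{\alpha'}G$ is a factor.
Thus the Connes spectrum of the modular automorphism group of $M\rtimes G$ is
the whole dual of $\R/T\Z$.
\end{proof}

\appendix
\section{Auxiliary results on real Lie groups}
Here $G$ is a real Lie group of dimension $n$.
We fix a Euclidean norm on $\fg$ and the corresponding right invariant metric.

\subsection{Norms in the Fourier algebra}

\begin{lemma}\label{Fourier}
There exist $C,\rho_1>0$ such that, if $0<\rho\leq\rho_1$ and
$\varphi\in C_c^\infty(G)$ is supported in $g\exp\{|Q|\leq\rho\}$, then
$$\|\varphi\|_{A(G)}\leq
C\max_{k\leq2n+1}\rho^k\sup_{|Q|\leq\rho}|\nabla_Q^k\varphi(g\exp Q)|.$$
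\end{lemma}

\begin{proof}
By translation, we may assume $g=e$.
Let $\theta(\exp Q)=\theta_0(Q/\rho)$, where $\theta_0\geq0$ is a fixed bump
function in the unit ball, and set $F(k,h)=\varphi(kh^{-1})\theta(h)$.
We expand $F$ in a Fourier series in the coordinates
$\rho^{-1}\log k$ and $\rho^{-1}\log h$.
This gives $F(k,h)=\sum_\nu c_\nu f_\nu(k)f'_\nu(h)$, where
$\|f_\nu\|_2\|f'_\nu\|_2=O(\rho^n)$ and $\sum_\nu|c_\nu|$ is at most a constant
times the maximum in the statement.
Now
$$\varphi(k)\int_G\theta(h)\,dh=\int_GF(kh,h)\,dh
=\sum_\nu c_\nu\langle\lambda_kf'_\nu,\overline{f_\nu}\rangle,$$
and $\int\theta$ is comparable to $\rho^n$.
\end{proof}

\subsection{Commutators}
Assume now that $G$ is connected and $\fg=[\fg,\fg]\neq0$.
The next lemma is a form of the Solovay-Kitaev theorem \cite{DN}, \cite{Ku}.
We include the proof because we need the constants to be independent of the
generators, and the paths to stay bounded.

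\begin{lemma}\label{SK}
Let $V$ be the closed unit ball about $e$.
There exist $\rho_0,C>0$ with the following property.
Suppose that every point of $V$ lies within $\rho_0$ of a finite set
$\Sigma\subset G$.
Then for all $k\in V$ and $0<\rho<1/2$, there is a path $e=k_0,k_1,\dots,k_l$
such that
$$k_{i+1}k_i^{-1}\in\Sigma\cup\Sigma^{-1},\qquad \dist(k_i,e)\leq C,$$
$$\dist(k_l,k)\leq\rho,\qquad l\leq C|\log\rho|^C.$$
\end{lemma}

\begin{proof}
The \textit{radius} of a word in $\Sigma\cup\Sigma^{-1}$ is the largest
distance from $e$ of the value of a terminal subword.
Suppose that every point of $V$ lies within $\rho\leq\rho_0$ of a word of
length at most $l$ and radius at most $R$.
All implied constants below depend only on $G$.

Given $k\in V$ and such a word $w$, we write $k=w\exp X$ with $X=O(\rho)$.
Since $\fg$ has a basis consisting of brackets, $X=\sum_{i=1}^n[Y_i,Z_i]$ with
$Y_i,Z_i=O(\rho^{1/2})$.
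Let $a_i$ and $b_i$ be words as above approximating $\exp Y_i$ and
$\exp Z_i$.
By the Campbell-Hausdorff formula,
$$w'=w\prod_{i=1}^na_ib_ia_i^{-1}b_i^{-1}$$
lies within $O(\rho^{3/2})$ of $k$, hence within $\rho^{5/4}$ if $\rho_0$ is
small.
Its length is at most $(4n+1)l$.
The value of a terminal subword of $w'$ has the form $vz$, where $v$ is a
terminal subword of $w$, $a_i$ or $b_i$, and $\dist(z,e)=O(\rho^{1/2})$.
So the radius of $w'$ is at most $R+O(\rho^{1/2})$.

We iterate this, starting from $\rho=\rho_0$, $l=1$ and $R=2$.
After $\nu$ steps the error is at most $\rho_0^{(5/4)^\nu}$ and the length is
at most $(4n+1)^\nu$, while the radii remain bounded.
\end{proof}

\begin{lemma}\label{regular}
The set $O_0=\{g\in G;\;[(\Ad g-1)\fg,\fg]=\fg\}$ is open and non-empty.
\end{lemma}

\begin{proof}
Openness is clear.
Let $\fg=\mathfrak h\oplus\fm$ be the Fitting decomposition for a regular
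element $Z$, so that $\mathfrak h$ is a nilpotent subalgebra and
$[\mathfrak h,\fm]=\fm$.
Then $[\fm,\fg]=\fm+[\fm,\fm]$ is an ideal.
The quotient by it is both nilpotent and perfect, hence zero.
For small $s>0$, the operator $\Ad(\exp sZ)-1$ is invertible on $\fm$, and so
$\exp sZ\in O_0$.
\end{proof}

\end{document}
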